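\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Pw}{\mathcal P(\omega)}
\newcommand{\U}{\mathcal U}
\newcommand{\rs}{{\restriction}}

\title{Deleting a point from $\omega^*$ can leave a normal space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a model of ZFC with a free ultrafilter $p$ on $\omega$ for which $\beta\omega\setminus\{p\}$ and $\omega^*\setminus\{p\}$ are normal. The point $p$ is not a butterfly point.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest questions about $\omega^*=\beta\omega\setminus\omega$, the Stone space of $\Pw/\mathrm{fin}$, is whether the removal of a point always destroys normality. Under CH it does. This was shown by Gillman \cite{Gillman} for points that are not $P$-points, and by Rajagopalan \cite{Raj} and Warren \cite{Warren} for $P$-points. Be\v{s}lagi\'c and van Douwen \cite{BvD} weakened the hypothesis to $\mathfrak r=\mathfrak c$, a consequence of Martin's Axiom. In ZFC, B{\l}aszczyk and Szyma\'nski \cite{BS} proved that $\omega^*\setminus\{p\}$ is not normal when $p$ is a limit point of a countable discrete subset of $\omega^*$. Logunov \cite{Logunov} and Terasawa \cite{Terasawa} proved, also in ZFC, that $\beta X\setminus\{p\}$ is not normal when $X$ is a metrizable space without isolated points and $p\in\beta X\setminus X$. The question for an arbitrary point of $\omega^*$ has remained open; see the problem lists of Hart and van Mill \cite{HvM90,HvM25}.

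A point $p\in\omega^*$ is a \emph{butterfly point} if it is in the closure of two disjoint relatively closed subsets of $\omega^*\setminus\{p\}$. It is a \emph{tie-point} if the two sets can be chosen to cover $\omega^*\setminus\{p\}$. Tie-points are a source of non-trivial automorphisms of $\Pw/\mathrm{fin}$ \cite{Vel,DS}, and they can consistently be eliminated \cite{vDKvM}. For $P$-points their elimination is an instance of the principle P-cohere, which Dow \cite{Dow} forces on the way to a model of $\mathfrak c>\aleph_2$ with only trivial automorphisms. Such coherence principles concern relatively clopen subsets of $\omega^*\setminus\{p\}$. It was not known whether the same can be done for closed sets at even one point, that is, whether there can be a point of $\omega^*$ that is not a butterfly point \cite{HvM25}.

We settle both problems. Every model of CH has a cardinal preserving extension in which some selective ultrafilter $p$ is not a butterfly point, and $\beta\omega\setminus\{p\}$ and $\omega^*\setminus\{p\}$ are normal (Theorem \ref{main}). In this extension there are points $z_\gamma\in\omega^*\setminus\{p\}$, for $\gamma<\omega_2$, such that every closed subset of $\beta\omega$ that has $p$ as a limit point contains $z_\gamma$ for all sufficiently large $\gamma$.

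We begin with a selective ultrafilter and split it $\omega_2$ times, each time setting aside one half as $z_\gamma$ and continuing with the other. A single step is a perfect set forcing related to those of Grigorieff \cite{Grigorieff} and Shelah \cite{ShelahUI}. Countable support is not suitable for combining the steps, because the argument behind Shelah's model without $P$-points \cite[Chapter VI]{ShelahPIF} would prevent the ultrafilter from extending to a $P$-point at the first limit stage. The main new device is to prescribe in advance, by means of a coherent family due to Koszmider \cite{Koszmider}, the rate at which the coordinates of a condition must begin to split. The fusion arguments are modelled on those of Baumgartner and Laver \cite{BL}. As in \cite{ShSt,Dow}, an unwanted object is reflected to a stage of cofinality $\omega_1$ and is then defeated by later generic reals.

Throughout, $\kappa=\omega_2$, the ground model $V$ satisfies CH, and $\U$ is a selective ultrafilter in $V$. Stronger conditions are smaller. Closures are taken in $\beta\omega$, and ``almost all'' means all but finitely many. If $h$ is a sequence of ordinals, then $h\wedge\gamma$ is the sequence $m\mapsto\min(h(m),\gamma)$.

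\section{Tools from the ground model}

The ultrafilter that we build will not be generated by a tower. The following observation is not needed later, but it shows that this is unavoidable.

\begin{proposition}[ZFC]
If $p\in\omega^*$ has a mod finite decreasing base $\langle d_\alpha:\alpha<\lambda\rangle$, then $p$ is a butterfly point.
\end{proposition}

\begin{proof}
Let $a_\alpha$ be the image of $p$ under the map sending $n$ to the next element of $d_\alpha$, and let $b_\alpha$ be its image under the map sending $n$ to the preceding element of $d_\alpha$. These are free ultrafilters containing $d_\alpha$, so both sequences converge to $p$. Fix $\gamma<\lambda$. Let $e\in p$ consist of every other element of $d_\gamma$, and let $e'\in p$ consist of every other element of $e$. Let $R$, respectively $L$, be the union of the intervals of $\omega\setminus e$ lying immediately to the right, respectively left, of a point of $e'$. Then $R$, $L$ and $e$ are pairwise disjoint, and $R\in a_\alpha$ and $L\in b_\alpha$ for all $\alpha\leq\gamma$. Hence no term of either sequence is $p$, and the closures of the two sequences do not meet outside $\overline{d_\gamma}$. As $\gamma$ was arbitrary, they meet only at $p$.
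\end{proof}

Selectivity will be used in the following form.

\begin{proposition}[Grigorieff \cite{Grigorieff}]\label{selective}
Suppose that $T\subset\omega^{<\omega}$ is a non-empty tree and that $\{m:t^\frown m\in T\}\in\U$ for every $t\in T$. Then $T$ has an infinite branch whose range is in $\U$.
\end{proposition}

The next statement is a form of Koszmider's theorem \cite{Koszmider} on coherent families of finite-to-one functions. We include the short proof.

\begin{proposition}\label{coherent}
One can assign to each countable $A\subset\kappa$ a sequence $F^A=\langle F^A_m:m\in\omega\rangle$ of finite subsets of $A$ so that
\begin{enumerate}
\item each $\alpha\in A$ is in $F^A_m$ for almost all $m$,
\item if $A\subset B$, then $F^B_m\cap A=F^A_m$ for almost all $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Say that sequences $F$ on $A$ and $F'$ on $A'$ cohere if $F_m\cap A'=F'_m\cap A$ for almost all $m$. Suppose that $F^n$ on $A_n$, for $n\in\omega$, satisfy (1) and cohere pairwise. Let $k(m)$ be the largest $k\leq m$ such that $F^n_m\cap A_l=F^l_m\cap A_n$ for all $n,l<k$. Then $F_m=\bigcup_{n<k(m)}F^n_m$ defines a sequence on $\bigcup_nA_n$ that satisfies (1) and coheres with every $F^n$.

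We define $F^A$ for $A\subset\delta$ by recursion on $\delta\leq\kappa$. At a successor step let $F^{A\cup\{\delta\}}_m=F^A_m\cup\{\delta\}$. There is nothing to do when $\delta$ has uncountable cofinality. Suppose that $\delta$ is the limit of an increasing sequence $\langle\delta_n:n\in\omega\rangle$, and write $\delta$ as the union of a chain $\langle B_\zeta:\zeta<\omega_1\rangle$ of countable sets. By the first paragraph we can recursively choose sequences $E^\zeta$ on $B_\zeta$ that satisfy (1) and cohere with all $E^\eta$ ($\eta<\zeta$) and all $F^{B_\zeta\cap\delta_n}$. For a countable unbounded $A\subset\delta$, choose $\zeta$ with $A\subset B_\zeta$ and let $F^A_m=E^\zeta_m\cap A$.
\end{proof}

We fix such an assignment in $V$. A \emph{frame} is a sequence $F=\langle F_m:m\in\omega\rangle$ of finite subsets of $\kappa$. It is a \emph{frame for} the countable set $A$ if every $F_m$ is a subset of $A$ and $\{m:F_m=F^A_m\}\in\U$.

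Give $\Pw^\kappa$ the product topology, and think of $u\in\Pw^\kappa$ as a matrix of zeros and ones with rows $u_\alpha$. For a frame $F$ let
\begin{align*}
h_F(u)(m)&=\min\bigl(\{\alpha\in F_m:m\notin u_\alpha\}\cup\{\kappa\}\bigr),\\
y^F_\alpha(u)&=\{m:\alpha\in F_m\text{ and }m\in u_\beta\text{ for all }\beta\in F_m\cap\alpha\}.
\end{align*}
In column $m$, then, we read the entries indexed by $F_m$ in increasing order and stop at the first zero. The place where we stop is $h_F(u)(m)$, and $y^F_\alpha(u)$ is the set of entries of row $\alpha$ that are read. The set $y^F_\alpha(u)$ is a continuous function of $v=u\rs\alpha$, and we also write it as $y^F_\alpha(v)$. Similarly, $h_F(u)\wedge(\alpha+1)$ is a continuous function of $v$ and $x=u_\alpha\cap y^F_\alpha(v)$, and we write it as $h_F(v,x)$.

\section{A poset of perfect sets}

A condition will leave free the entries that are read, and will compute the others row by row.

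\begin{definition}
A condition $q\in P$ consists of a countable set $A_q\subset\kappa$, called its support, a frame $F^q$ for $A_q$, and continuous functions
\[
\rho^q_\alpha:\Pw^\alpha\times\Pw\to\Pw\qquad(\alpha\in A_q).
\]
We require, writing $y=y^{F^q}_\alpha(v)$, that
\begin{enumerate}
\item $\rho^q_\alpha(v,x)$ depends only on $v\rs A_q$ and $x\cap y$,
\item $\rho^q_\alpha(v,x)\cap y=x\cap y$.
\end{enumerate}
For $\alpha\notin A_q$ we put $\rho^q_\alpha(v,x)=x$. We say that $u$ \emph{obeys $q$ at $\alpha$} if $\rho^q_\alpha(u\rs\alpha,u_\alpha)=u_\alpha$. Let $[q]$ be the set of $u\in\Pw^\kappa$ that obey $q$ at every $\alpha$, and let $r\leq q$ if $A_r\supset A_q$ and $[r]\subset[q]$. We write $r\leq_kq$ if, in addition, $F^r_m=F^q_m$ for all $m<k$.
\end{definition}

The set $[q]$ is compact and depends only on the rows in $A_q$. Each map $\rho^q_\alpha(v,\cdot)$ is idempotent, so $u$ obeys $q$ at $\alpha$ exactly when $u_\alpha$ is in the range of $\rho^q_\alpha(u\rs\alpha,\cdot)$. In particular, a sequence of length $\gamma$ that obeys $q$ at all $\alpha<\gamma$ extends to a member of $[q]$.

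All of our conditions are built in the same way. Suppose that $F$ is a frame for $A$ and that $\sigma_\alpha(v,x)$, for $\alpha\in A$, are continuous functions depending only on $v\rs A$ and $x$. The condition \emph{generated} by these data has support $A$, frame $F$, and
\[
\rho_\alpha(v,x)=(x\cap y)\cup\bigl(\sigma_\alpha(v,x\cap y)\setminus y\bigr),\qquad\text{where }y=y^F_\alpha(v).
\]
Say that $F$ \emph{fits $q$ at $m$} if $F_m=\emptyset$ or $F_m\cap A_q=F^q_m$.

\begin{lemma}\label{obey}
Let $q'$ be generated by $A$, $F$ and $\langle\sigma_\alpha:\alpha\in A\rangle$. Let $u\in[q']$, $\alpha\in A$ and $y=y^F_\alpha(u)$. Suppose that
\[
w=\sigma_\alpha(u\rs\alpha,u_\alpha\cap y)=\rho^q_\alpha(u\rs\alpha,x)
\]
for a condition $q$ and a set $x$ with $x\cap y=u_\alpha\cap y$. Suppose also that $w$ agrees with $u_\alpha$ at every $m\in y$ at which $F$ does not fit $q$. Then $u_\alpha=w$, and so $u$ obeys $q$ at $\alpha$.
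\end{lemma}

\begin{proof}
The sets $u_\alpha$ and $w$ agree outside $y$ because $u\in[q']$. Let $m\in y$ be such that $F$ fits $q$ at $m$. If $\alpha\in A_q$ then $m\in y^{F^q}_\alpha(u)$, and otherwise $w=x$. In both cases $w$ agrees at $m$ with $x$, and therefore with $u_\alpha$.
\end{proof}

Suppose that we are given finitely many conditions and a countable set $A$ containing their supports. By Proposition \ref{coherent} there is $d\in\U$ such that $F^A_m\cap A_q=F^q_m$ for all $m\in d$ and each of the given conditions $q$. For any such $d$, the frame that equals $F^A$ on $d$ and is empty elsewhere is a frame for $A$ that fits each of the conditions at every $m$. We call it a \emph{common frame} for them.

For example, let $A\supset A_q$, let $F$ agree with $F^q$ below $k$ and with a common frame from $k$ on, and let $\sigma_\alpha=\rho^q_\alpha$. By Lemma \ref{obey} these data generate a condition $q'\leq_kq$ with support $A$. Thus supports can always be enlarged.

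For $q\in P$ and $k\leq\omega$ let $H_k(q)=\prod_{m<k}(F^q_m\cup\{\kappa\})$.

\begin{lemma}\label{pieces}
Let $q\in P$ and $F=F^q$.
\begin{enumerate}
\item The map $h_F$ takes $[q]$ onto $H_\omega(q)$. For $u\in[q]$ and $\alpha\in A_q$, the row $u_\alpha$ is determined by $h_F(u)\wedge(\alpha+1)$.
\item For $k<\omega$ and $s\in H_k(q)$ there is a condition $q_s$ with support $A_q$ such that $[q_s]=\{u\in[q]:h_F(u)\rs k=s\}$.
\item If a clopen set $O$ depends only on rows in $A_q$ and meets $[q]$, then $[q_s]\subset O$ for some such $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\in H_\omega(q)$. Induction on $\alpha$ shows that $u\in[q]$ and $h_F(u)=h$ if and only if
\[
u_\alpha=\rho^q_\alpha\bigl(u\rs\alpha,\{m:h(m)>\alpha\}\bigr)\qquad\text{for all }\alpha\in A_q.
\]
This gives (1). For (2), replace the first $k$ terms of $F$ by $\emptyset$ and take the condition generated by
\[
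\sigma_\alpha(v,x)=\rho^q_\alpha\bigl(v,x\cup\{m<k:s(m)>\alpha\}\bigr).
\]
By (1) and compactness, $h_F$ induces a homeomorphism from the set $\{u\rs A_q:u\in[q]\}$ onto $H_\omega(q)$, and (3) follows.
\end{proof}

Consequently, for each clopen set $O$, the conditions $r$ such that $[r]$ is contained in $O$ or disjoint from $O$ are dense. A generic filter therefore determines a point $g\in\Pw^\kappa$. If a clopen set $O$ depends only on rows in $A_q$, then
\begin{equation}\label{clopen}
q\Vdash\dot g\in O\quad\text{if and only if}\quad[q]\subset O.
\end{equation}
It also follows that $\{q_s:s\in H_k(q)\}$ is predense below $q$ for each $k<\omega$.

For $\gamma\leq\kappa$ let $P_\gamma=\{q\in P:A_q\subset\gamma\}$. The restriction $q\rs\gamma$ has support $A_q\cap\gamma$, frame $\langle F^q_m\cap\gamma:m\in\omega\rangle$, and functions $\rho^q_\alpha$ for $\alpha\in A_q\cap\gamma$. It is a condition by Proposition \ref{coherent}. The set $[q\rs\gamma]$ consists of the points whose first $\gamma$ rows extend to a member of $[q]$. Hence restriction preserves the order, and $q\leq q\rs\gamma$.

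\begin{lemma}\label{cc}
If $\gamma\leq\delta\leq\kappa$, $q\in P_\delta$, and $r\in P_\gamma$ extends $q\rs\gamma$, then $q$ and $r$ have a common extension in $P_\delta$. Moreover, $|P_\gamma|\leq\aleph_1$ for $\gamma<\kappa$, and $P$ has the $\aleph_2$-chain condition.
\end{lemma}

\begin{proof}
Take a common frame on $A_q\cup A_r$, and let $\sigma_\alpha$ be $\rho^r_\alpha$ for $\alpha<\gamma$ and $\rho^q_\alpha$ for $\alpha\geq\gamma$. By Lemma \ref{obey} the resulting condition extends $q$ and $r$. The bound on $|P_\gamma|$ follows from CH.

Let $\langle q_\gamma:\gamma<\kappa\rangle$ be a sequence of conditions. If $\gamma$ has cofinality $\omega_1$, then $q_\gamma\rs\gamma\in P_\beta$ for some $\beta<\gamma$. By the pressing down lemma and the bound on $|P_\beta|$, the value of $q_\gamma\rs\gamma$ is constant on an unbounded set. Choose $\gamma<\gamma'$ in this set with $q_\gamma\in P_{\gamma'}$. Then $q_\gamma\leq q_{\gamma'}\rs\gamma'$, so $q_\gamma$ and $q_{\gamma'}$ are compatible.
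\end{proof}

Thus $P_\gamma$ is a complete suborder of $P_\delta$. A $P_\gamma$-generic filter $G_\gamma$ determines $g\rs\gamma$. If $q\in P_\delta$ and $q\rs\gamma\in G_\gamma$, then $G_\gamma$ can be extended, by further forcing, to a $P_\delta$-generic filter containing $q$.

\section{Fusion and the generic ultrafilters}

In this section we show that, for each $\xi\leq\kappa$, the columns in which the reading of $g$ stops at $\xi$ generate an ultrafilter together with $\U$. The first lemma lets us strengthen a condition in the event that finitely many columns stop at prescribed places, while keeping all the other outcomes in those columns possible.

\begin{lemma}\label{glue}
Let $r\leq q$, let $E\subset\omega$ be finite, and let $F$ be a frame for $A_r$ that fits $q$ at every $m$ and fits $r$ at every $m\notin E$. Suppose that $h_F(u)\rs E$ has the same value $s$ for all $u\in[r]$. Then there is $q'\leq q$, with support $A_r$ and frame $F$, such that
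\[
\{u\in[q']:h_F(u)\rs E=s\}\subset[r].
\]
\end{lemma}

\begin{proof}
Let $q'$ be generated by $A_r$, $F$ and
\[
\sigma_\alpha(v,x)=
\begin{cases}
\rho^r_\alpha(v,x)&\text{if }h_F(v,x)\rs E=s\wedge(\alpha+1),\\
\rho^q_\alpha(v,x)&\text{otherwise.}
\end{cases}
\]
The two cases are clopen. Fix $u\in[q']$, and let $\gamma\leq\kappa$ be the largest ordinal with $(h_F(u)\rs E)\wedge\gamma=s\wedge\gamma$. Along $u$, the first case applies for $\alpha<\gamma$ and the second for $\alpha\geq\gamma$.

We show by induction that $u$ obeys $r$ at each $\alpha\in A_r\cap\gamma$. Let $y=y^F_\alpha(u)$ and $w=\rho^r_\alpha(u\rs\alpha,u_\alpha\cap y)$. By the inductive hypothesis, $(u\rs\alpha)^\frown w$ extends to a member of $[r]$. Hence, for $m\in E\cap y$, we have $m\in w$ if and only if $s(m)>\alpha$. Since $\alpha<\gamma$, this is equivalent to $m\in u_\alpha$. So Lemma \ref{obey} applies.

It follows that $u\rs\gamma$ extends to a member of $[r]\subset[q]$. By Lemma \ref{obey}, $u$ also obeys $q$ at every $\alpha\geq\gamma$, and so $u\in[q]$. If $h_F(u)\rs E=s$, then $\gamma=\kappa$ and $u\in[r]$.
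\end{proof}

\begin{lemma}\label{dense}
If $q\in P_\delta$, $k<\omega$, and $D\subset P_\delta$ is open and dense below $q$, then there is $q'\leq_kq$ in $P_\delta$ such that $q'_s\in D$ for all $s\in H_k(q)$.
\end{lemma}

\begin{proof}
Given $s\in H_k(q)$, choose $r\leq q_s$ in $D$. Apply Lemma \ref{glue} with $E=k$ and with a frame that equals $F^q$ below $k$ and equals a common frame for $q$ and $r$ from $k$ on. This gives $q'\leq_kq$ with $q'_s\leq r$. Repeat this for each of the finitely many $s$ in turn.
\end{proof}

\begin{definition}
For a countable set $A\subset\kappa$ in $V$, $d\in\U$ and $\xi\in A\cup\{\kappa\}$, let
\[
Z_u(A,d,\xi)=\{m\in d:h_{F^A}(u)(m)=\xi\}.
\]
We omit the subscript when $u$ is the generic point $g$. For $\delta\leq\kappa$ and $\xi\in\delta\cup\{\kappa\}$, let $z^\delta_\xi$ be the filter generated in $V[G_\delta]$ by the sets $Z(A,d,\xi)$ with $A\subset\delta$.
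\end{definition}

By Proposition \ref{coherent},
\begin{equation}\label{directed}
Z(B,d,\xi)\subset^*Z(A,d,\xi)\qquad\text{if }A\subset B\text{ and }\xi\in A\cup\{\kappa\}.
\end{equation}
Since we may remove finitely many points from $d$, the generators form a directed family. They are non-empty. Indeed, given $q$ with $A\subset A_q$, there is $m\in d$ such that $F^q_m\cap A=F^A_m$ and $\xi\in F^A_m\cup\{\kappa\}$, and any $q_s$ with $s(m)=\xi$ forces $m\in Z(A,d,\xi)$. So $z^\delta_\xi$ is a proper filter extending $\U$.

For $\beta<\delta$, let $\xi^\beta=\xi$ if $\xi<\beta$, and let $\xi^\beta=\kappa$ otherwise. Proposition \ref{coherent} also gives
\begin{equation}\label{restrict}
z^\beta_{\xi^\beta}\subset z^\delta_\xi.
\end{equation}

We can now state the main lemma. As usual, $\theta$ is a large regular cardinal, and elementary submodels of $H(\theta)$ are assumed to contain $\U$ and the assignment $A\mapsto F^A$.

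\begin{lemma}\label{mainlemma}
Let $\delta\leq\kappa$ and $\xi\in\delta\cup\{\kappa\}$. Suppose that $\dot e$ is a $P_\delta$-name for a subset of $\omega$ and that $q\in P_\delta$ forces that $\dot e$ meets every member of $\dot z^\delta_\xi$. Then the following hold in $P_\delta$.
\begin{enumerate}
\item[(a)] For each $k<\omega$, the set of $m$ such that some $r\leq_kq$ forces $m\in\dot e$ belongs to $\U$.
\item[(b)] For each countable $N\prec H(\theta)$ containing $\delta,\xi,q,\dot e$, there is $q^*\leq q$ that forces $\dot e\in\dot z^\delta_\xi$ and has the following property: for every dense open $D\subset P_\delta$ in $N$, some finite subset of $D\cap N$ is predense below $q^*$.
\end{enumerate}
In particular, $P_\delta$ forces that $\dot z^\delta_\xi$ is an ultrafilter.
\end{lemma}

\begin{proof}
The last assertion follows from (b). We argue by induction on $\delta$, for all $\xi$ simultaneously, and we begin with (a).

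Suppose first that $F^q_j=\emptyset$ for all $j<k$. The set of $m$ that some extension of $q$ forces into $\dot e$ is a ground model set that is forced by $q$ to contain $\dot e$. It therefore belongs to $\U$. Any extension of $q$ has a further extension whose frame is empty below $k$, so (a) holds in this case.

Otherwise, let $\beta$ be the largest element of $\bigcup_{j<k}F^q_j$. For $s\in H_k(q)$ define $s^\beta\in H_k(q\rs\beta)$ by $s^\beta(j)=s(j)^\beta$. The conditions $q_s\rs\beta$ and $(q\rs\beta)_{s^\beta}$ extend each other. For $m\in\omega$, let $D_m$ be the set of $r\in P_\beta$ for which there is $t\in H_k(q\rs\beta)$ such that
\begin{enumerate}
\item[(i)] $r\leq(q\rs\beta)_t$,
\item[(ii)] for each $s\in H_k(q)$ with $s^\beta=t$, there is $r^s\leq q_s$ in $P_\delta$ such that $r^s\Vdash m\in\dot e$ and $r\leq r^s\rs\beta$.
\end{enumerate}
Each $D_m$ is open. Let $\dot e'$ be the $P_\beta$-name for $\{m:D_m\cap G_\beta\neq\emptyset\}$.

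\begin{claim}
The condition $q\rs\beta$ forces that $\dot e'\in\dot z^\beta_{\xi^\beta}$.
\end{claim}

\noindent Let $G_\beta$ contain $q\rs\beta$, and let $t\in H_k(q\rs\beta)$ be such that $(q\rs\beta)_t\in G_\beta$. For each $s\in H_k(q)$ with $s^\beta=t$, define in $V[G_\beta]$
\[
e_s=\{m:(\exists r\leq q_s)\ r\rs\beta\in G_\beta\text{ and }r\Vdash m\in\dot e\}.
\]
If $G_\beta$ is extended to a $P_\delta$-generic filter containing $q_s$, then the value of $\dot e$ is a subset of $e_s$. By \eqref{restrict}, $e_s$ meets every member of $z^\beta_{\xi^\beta}$. This filter is an ultrafilter by the inductive hypothesis, so it contains $e_s$. The intersection of the finitely many sets $e_s$ is contained in the value of $\dot e'$, which proves the claim.

\medskip

By (a) for $\beta$, the set of $m$ such that some $\bar r\leq_kq\rs\beta$ in $P_\beta$ forces $m\in\dot e'$ belongs to $\U$. Fix such $m$ and $\bar r$. We find $r\leq_kq$ that forces $m\in\dot e$.

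Since $D_m$ is dense below $\bar r$, Lemma \ref{dense} lets us assume that $\bar r_t\in D_m$ for every $t\in H_k(q\rs\beta)$. Hence for every $s\in H_k(q)$ there is $r^s\leq q_s$ such that
\[
r^s\Vdash m\in\dot e\qquad\text{and}\qquad\bar r_{s^\beta}\leq r^s\rs\beta.
\]
Let $A$ be the union of the supports of $\bar r$ and all the $r^s$. Let $F$ be a frame for $A$ that equals $F^q$ below $k$ and equals a common frame for these conditions from $k$ on. Note that $F$ fits $\bar r$ everywhere. For $\alpha<\beta$ let $\sigma_\alpha=\rho^{\bar r}_\alpha$. If $\alpha\geq\beta$, then $v=u\rs\alpha$ and $x=u_\alpha\cap y^F_\alpha(v)$ determine the sequence $s=h_F(u)\rs k$, because $F_j\subset\beta+1$ for $j<k$. With this $s$, put $\sigma_\alpha(v,x)=\rho^{r^s}_\alpha(v,x)$. Let $r$ be the condition generated by these data.

Let $u\in[r]$ and $s=h_F(u)\rs k$. We check that $u\in[r^s]$. By Lemma \ref{obey}, $u\in[\bar r]$, and so $u\in[\bar r_{s^\beta}]\subset[r^s\rs\beta]$. Next let $y=y^F_\beta(u)$ and $w=\rho^{r^s}_\beta(u\rs\beta,u_\beta\cap y)$. The sequence $(u\rs\beta)^\frown w$ extends to a member of $[r^s]\subset[q_s]$. Hence, for $j\in y\cap k$, each of $j\in w$ and $j\in u_\beta$ is equivalent to $s(j)>\beta$. By Lemma \ref{obey}, $u$ obeys $r^s$ at $\beta$. For $\alpha>\beta$ the set $y^F_\alpha(u)$ is disjoint from $k$, and the same lemma shows that $u$ obeys $r^s$ at $\alpha$.

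We have shown that $r_s\leq r^s$ for every $s\in H_k(q)$. Therefore $r\leq_kq$ and $r\Vdash m\in\dot e$. This proves (a).

\medskip

We turn to (b). Let $A=N\cap\delta$, and let $\langle E_i:i\in\omega\rangle$ list the dense open subsets of $P_\delta$ that belong to $N$. We construct integers $m_0<m_1<\cdots$ and conditions $q^i,r^i\in N\cap P_\delta$, starting with $q^0=q$. Writing $k_0=0$ and $k_{i+1}=m_i+1$, we arrange that
\begin{enumerate}
\item $q^{i+1}\leq_{k_i}q^i$,
\item the frame of $q^{i+1}$ is empty on $[k_i,m_i)$ and equals $F^A_{m_i}$ at $m_i$,
\item $r^i\Vdash m_i\in\dot e$, and every $u\in[q^{i+1}]$ with $h_{F^A}(u)(m_i)=\xi$ is in $[r^i]$,
\item $q^{i+1}_s\in E_i$ for all $s\in H_{k_{i+1}}(q^{i+1})$.
\end{enumerate}

Suppose that $q^i$ has been chosen. Its support is a subset of $A$, and it forces that $\dot e\cap Z(A,\omega,\xi)$ meets every member of $\dot z^\delta_\xi$. Let $d_i$ be the set of $m\geq k_i$ such that $F^A_m\cap A_{q^i}=F^{q^i}_m$ and some $r\leq_{k_i}q^i$ forces $m\in\dot e\cap Z(A,\omega,\xi)$. By (a), $d_i\in\U$. We show that any $m\in d_i$ can serve as $m_i$.

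We may enlarge the support of the witness $r$ so that it contains $F^A_m$. Although $A$ need not belong to $N$, the statement $m\in Z(A,\omega,\xi)$ involves only $m$, $\xi$ and the finite set $F^A_m\in N$. By elementarity there is such a witness $r^i$ in $N$. By \eqref{clopen}, $h_{F^A}(u)(m)=\xi$ for all $u\in[r^i]$. Consider a frame for $A_{r^i}$ that equals $F^{q^i}$ below $k_i$, is empty on $[k_i,m)$, equals $F^A_m$ at $m$, and equals a common frame for $q^i$ and $r^i$ above $m$. It fits $q^i$ everywhere, it fits $r^i$ except possibly at $m$, and it can be chosen in $N$. Working in $N$, apply Lemma \ref{glue} with $E=\{m\}$, and then Lemma \ref{dense} with $k=m+1$ and $D=E_i$. The result is a condition $q^{i+1}$ satisfying (1)--(4).

If all these choices are made using a fixed well-ordering, then the possible finite sequences $\langle m_0,\dots,m_{i-1}\rangle$ form a tree as in Proposition \ref{selective}. We can therefore carry out the construction so that $d=\{m_i:i\in\omega\}\in\U$. Let $F$ equal $F^A$ on $d$ and be empty elsewhere. Then $F$ is a frame for $A$, and it agrees with $F^{q^i}$ below $k_i$. Let $C=\bigcap_i[q^i]$.

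\begin{claim}
There is a condition $q^*$ with support $A$ and frame $F$ such that $[q^*]=C$.
\end{claim}

\noindent By Lemma \ref{pieces}(1) and compactness, $h_F$ maps $C$ onto $\prod_m(F_m\cup\{\kappa\})$. Fix $\alpha\in A$ and $n\in\omega$. For some $i$, the set $E_i$ consists of conditions that have $\alpha$ in their support and decide whether $n\in\dot g_\alpha$. By (4) and \eqref{clopen}, for $u\in[q^{i+1}]$ the truth of $n\in u_\alpha$ depends only on $s=h_F(u)\rs k_{i+1}$. In fact it depends only on $s\wedge(\alpha+1)$. To see this, take two sequences with the same truncation, extend both by the constant value $\kappa$, and apply Lemma \ref{pieces}(1) to $q^{i+1}$.

It follows that, for $u\in C$, the row $u_\alpha$ is a continuous function of $h_F(u)\wedge(\alpha+1)$. Let $\sigma_\alpha(v,x)$ be the value of this function at $h_F(v,x)$, and let $q^*$ be generated by $A$, $F$ and these $\sigma_\alpha$. Then $C\subset[q^*]$. Conversely, given $u\in[q^*]$, choose $u'\in C$ with $h_F(u')=h_F(u)$. By Lemma \ref{pieces}(1), $u\rs A=u'\rs A$. Since $C$ depends only on the rows in $A$, we get $u\in C$. This proves the claim.

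\medskip

Thus $q^*\leq q^i$ for every $i$, and (4) provides the required finite predense sets. Suppose that $r\leq q^*$ forces $m_i\in Z(A,d,\xi)$. By \eqref{clopen} and (3), $[r]\subset[r^i]$, and also $A_{r^i}\subset A\subset A_r$. So $r\leq r^i$, and $r$ forces $m_i\in\dot e$. Therefore $q^*$ forces $Z(A,d,\xi)\subset\dot e$, and (b) is proved.
\end{proof}

Let $G$ be $P$-generic. From now on we write $p=z^\kappa_\kappa$, and $z_\gamma=z^\kappa_\gamma$ for $\gamma<\kappa$. These are free ultrafilters in $V[G]$. Since $g_\gamma\in p$ and $\omega\setminus g_\gamma\in z_\gamma$, no $z_\gamma$ is equal to $p$.

\begin{corollary}\label{cardinals}
The poset $P$ is proper and $\omega^\omega$-bounding, and it preserves cardinals. In $V[G]$ we have $\mathfrak d=\mathfrak u=\aleph_1$ and $\mathfrak c=\aleph_2$, and $p$ is a selective ultrafilter of character $\aleph_2$.
\end{corollary}

\begin{proof}
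Lemma \ref{mainlemma}(b), applied to the name for $\omega$, gives the first two assertions. Cardinals are then preserved by Lemma \ref{cc}. By properness, each real of $V[G]$ is the value of a name built from countably many conditions, so $\mathfrak c\leq\aleph_2$. The ultrafilter $z_0$ is generated by $\U$ and $\omega\setminus g_0$, so $\mathfrak u=\aleph_1$. By \eqref{restrict}, any $\aleph_1$ generators of $p$ all belong to some $z_\gamma$. Hence $p$ has character $\aleph_2$.

Any countably many generators of $p$ have their parameters in a countable set from $V$. By \eqref{directed} and the fact that $\U$ is a $P$-point, they have a pseudo-intersection in $p$. Since $\U$ is a $Q$-point and the extension is $\omega^\omega$-bounding, $p$ is also a $Q$-point. So $p$ is selective.
\end{proof}

\section{Closed sets and the proof of the theorem}

In a condition, a row is free only in those columns where the earlier rows of the frame have no zero. When we enlarge the lower part of a condition, we may therefore prescribe the upper rows in all the columns that have ceased to be free. This is what forces the points $z_\gamma$ into every closed set that accumulates at $p$.

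\begin{lemma}\label{tail}
In $V[G]$, if $S\subset\beta\omega\setminus\{p\}$ and $p\in\overline S$, then there is $\delta<\kappa$ such that $z_\gamma\in\overline S$ whenever $\delta\leq\gamma<\kappa$.
\end{lemma}

\begin{proof}
We may take a name $\dot S$ for which the hypotheses are forced by every condition. Let $A\subset\kappa$ be countable and let $d\in\U$. It is forced that $Z(A,d,\kappa)$ belongs to some member of $\dot S$, and this member omits some generator of $p$. So there is a maximal antichain $W(A,d)$ each element of which forces, for a particular pair $(A',d')$, that
\begin{equation}\label{meets}
Z(A,d,\kappa)\setminus Z(A',d',\kappa)\text{ belongs to some member of }\dot S.
\end{equation}
Each $W(A,d)$ has size at most $\aleph_1$, and for $\beta<\kappa$ there are only $\aleph_1$ pairs $(A,d)$ with $A\subset\beta$. Hence there is $\delta<\kappa$ of cofinality $\omega_1$ such that, whenever $A\subset\delta$, the antichain $W(A,d)$ is contained in $P_\delta$ and all the associated sets $A'$ are subsets of $\delta$.

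Suppose, towards a contradiction, that $\delta\leq\gamma<\kappa$ and that a condition $q$ forces that $Z(B,d,\gamma)$ belongs to no member of $\dot S$. By enlarging the support of $q$ and using \eqref{directed}, we may assume that $B=A_q$. Let $A=B\cap\delta$. By shrinking $d$ we may also assume that
\begin{equation}\label{ond}
\gamma\in F^q_m=F^B_m\quad\text{and}\quad F^q_m\cap\delta=F^A_m\qquad\text{for all }m\in d.
\end{equation}
Choose $r\in P_\delta$ extending both $q\rs\delta$ and an element of $W(A,d)$, and let $(A',d')$ be the pair associated with that element. We may assume that $A'\subset A_r$.

Take a common frame $F$ for $q$ and $r$ on $B\cup A_r$ such that, whenever $F_m\neq\emptyset$, we have $m\in d'$ and $F^{A'}_m\subset F_m$. Let $q'$ be generated by $B\cup A_r$, $F$ and
\[
\sigma_\alpha(v,x)=
\begin{cases}
\rho^r_\alpha(v,x)&\text{if }\alpha<\delta,\\
\rho^q_\alpha\bigl(v,\,x\cup(\omega\setminus y^F_\alpha(v))\bigr)&\text{if }\delta\leq\alpha<\gamma,\\
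\rho^q_\alpha\bigl(v,\,x\cap y^F_\alpha(v)\bigr)&\text{if }\gamma\leq\alpha.
\end{cases}
\]
By Lemma \ref{obey}, each $u\in[q']$ satisfies $u_\alpha=\sigma_\alpha(u\rs\alpha,u_\alpha\cap y^F_\alpha(u))$ for all $\alpha\in B\cup A_r$, and $q'$ extends both $r$ and $q$.

Let $u\in[q']$ and $m\in Z_u(A,d,\kappa)\setminus Z_u(A',d',\kappa)$. Then $m\notin y^F_\alpha(u)$ for every $\alpha\geq\delta$. Indeed, otherwise $F_m\neq\emptyset$ and $m\in u_\beta$ for all $\beta\in F_m\cap\delta$, which would put $m$ in $Z_u(A',d',\kappa)$.

On the other hand, $m\in u_\beta$ for all $\beta\in F^q_m\cap\delta$, by \eqref{ond}. We claim that, for each $\alpha\in F^q_m$ with $\delta\leq\alpha\leq\gamma$,
\[
m\in u_\alpha\quad\text{if and only if}\quad\alpha<\gamma.
\]
Assume this for the earlier such ordinals. Then $m\in y^{F^q}_\alpha(u)$, so $\rho^q_\alpha(u\rs\alpha,\cdot)$ leaves the entry at $m$ unchanged. Since $m\notin y^F_\alpha(u)$, the set to which this map is applied in the definition of $\sigma_\alpha$ contains $m$ if $\alpha<\gamma$, and omits $m$ if $\alpha=\gamma$. This completes the induction, and it shows that $m\in Z_u(B,d,\gamma)$.

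Applying \eqref{clopen} to each $m$ separately, we see that $q'$ forces
\[
Z(A,d,\kappa)\setminus Z(A',d',\kappa)\subset Z(B,d,\gamma).
\]
Since $q'\leq r$, it follows from \eqref{meets} that $q'$ forces $Z(B,d,\gamma)$ to belong to a member of $\dot S$. This contradicts $q'\leq q$.
\end{proof}

\begin{theorem}\label{main}
Assume CH. There is a proper, $\omega^\omega$-bounding poset with the $\aleph_2$-chain condition which forces that $\mathfrak c=\aleph_2$ and that there is a selective ultrafilter $p$ such that
\begin{enumerate}
\item no two disjoint relatively closed subsets of $\beta\omega\setminus\{p\}$ both have $p$ in their closure, so that $p$ is not a butterfly point,
\item $\beta\omega\setminus\{p\}$ and $\omega^*\setminus\{p\}$ are normal.
\end{enumerate}
\end{theorem}

\begin{proof}
We use $P$ and $p$ as above. By Lemma \ref{cc} and Corollary \ref{cardinals}, only (1) and (2) remain to be checked. Suppose that $S_0$ and $S_1$ are relatively closed in $\beta\omega\setminus\{p\}$ and that $p\in\overline{S_0}\cap\overline{S_1}$. By Lemma \ref{tail} there is $\gamma$ with $z_\gamma\in\overline{S_0}\cap\overline{S_1}$. Since $z_\gamma\neq p$, it belongs to $S_0\cap S_1$. This proves (1).

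By (1), of any two disjoint closed subsets of $\beta\omega\setminus\{p\}$, one is closed in $\beta\omega$. It is then disjoint from the closure of the other, and so a clopen subset of $\beta\omega$ separates them. Thus $\beta\omega\setminus\{p\}$ is normal, and so is its closed subspace $\omega^*\setminus\{p\}$.
\end{proof}

\begin{corollary}
If ZFC is consistent, then the statement that $\omega^*\setminus\{p\}$ is non-normal for every $p\in\omega^*$ is independent of ZFC.
\end{corollary}

\begin{proof}
The statement follows from CH by \cite{Gillman,Raj,Warren}, and it fails in the model of Theorem \ref{main}.
\end{proof}

The proof of the chain condition uses $\kappa=\omega_2$. We do not know whether $\omega^*\setminus\{p\}$ can be normal when $\mathfrak c>\aleph_2$, or when all automorphisms of $\Pw/\mathrm{fin}$ are trivial.

\begin{thebibliography}{99}

\bibitem{BL} J.~E. Baumgartner and R. Laver, \emph{Iterated perfect-set forcing}, Ann. Math. Logic \textbf{17} (1979), 271--288.

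\bibitem{BvD} A. Be\v{s}lagi\'c and E.~K. van Douwen, \emph{Spaces of nonuniform ultrafilters in spaces of uniform ultrafilters}, Topology Appl. \textbf{35} (1990), 253--260.

\bibitem{BS} A. B{\l}aszczyk and A. Szyma\'nski, \emph{Some non-normal subspaces of the \v{C}ech--Stone compactification of a discrete space}, Eighth Winter School on Abstract Analysis, Prague, 1980, 35--38.

\bibitem{vDKvM} E.~K. van Douwen, K. Kunen and J. van Mill, \emph{There can be $C^*$-embedded dense proper subspaces in $\beta\omega-\omega$}, Proc. Amer. Math. Soc. \textbf{105} (1989), 462--470.

\bibitem{Dow} A. Dow, \emph{Automorphisms of $\mathcal P(\omega)/\mathrm{fin}$ and large continuum}, arXiv preprint, 2022.

\bibitem{DS} A. Dow and S. Shelah, \emph{Tie-points and fixed-points in $\mathbb N^*$}, Topology Appl. \textbf{155} (2008), 1661--1671.

\bibitem{Gillman} L. Gillman, \emph{The space $\beta N$ and the continuum hypothesis}, General Topology and its Relations to Modern Analysis and Algebra II, Academia, Prague, 1967, 144--146.

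\bibitem{Grigorieff} S. Grigorieff, \emph{Combinatorics on ideals and forcing}, Ann. Math. Logic \textbf{3} (1971), 363--394.

\bibitem{HvM90} K.~P. Hart and J. van Mill, \emph{Open problems on $\beta\omega$}, Open Problems in Topology, North-Holland, Amsterdam, 1990, 97--125.

\bibitem{HvM25} K.~P. Hart and J. van Mill, \emph{Problems on $\beta\mathbb N$}, Topology Appl. \textbf{364} (2025).

\bibitem{Koszmider} P. Koszmider, \emph{On coherent families of finite-to-one functions}, J. Symbolic Logic \textbf{58} (1993), 128--138.

\bibitem{Logunov} S. Logunov, \emph{On non-normality points and metrizable crowded spaces}, Comment. Math. Univ. Carolin. \textbf{48} (2007), 523--527.

\bibitem{Raj} M. Rajagopalan, \emph{$\beta N-N-\{p\}$ is not normal}, J. Indian Math. Soc. \textbf{36} (1972), 173--176.

\bibitem{ShelahUI} S. Shelah, \emph{$\mathrm{Con}(\mathfrak u>\mathfrak i)$}, Arch. Math. Logic \textbf{31} (1992), 433--443.

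\bibitem{ShelahPIF} S. Shelah, \emph{Proper and Improper Forcing}, second edition, Springer, Berlin, 1998.

\bibitem{ShSt} S. Shelah and J. Stepr\=ans, \emph{PFA implies all automorphisms are trivial}, Proc. Amer. Math. Soc. \textbf{104} (1988), 1220--1225.

\bibitem{Terasawa} J. Terasawa, \emph{$\beta X-\{p\}$ are non-normal for non-discrete spaces $X$}, Topology Proc. \textbf{31} (2007), 309--317.

\bibitem{Vel} B. Veli\v{c}kovi\'c, \emph{OCA and automorphisms of $\mathcal P(\omega)/\mathrm{fin}$}, Topology Appl. \textbf{49} (1993), 1--13.

\bibitem{Warren} N.~M. Warren, \emph{Properties of Stone--\v{C}ech compactifications of discrete spaces}, Proc. Amer. Math. Soc. \textbf{33} (1972), 599--606.

\end{thebibliography}

\end{document}
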